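\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\title{Dirichlet minimizing multiple-valued functions\\
with transcendental frequency}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\pt}[1]{[\![#1]\!]}

\begin{document}
\maketitle

\begin{abstract}
We show that Almgren's frequency of a Dirichlet minimizing
multiple-valued function need not be rational, or even algebraic. The
examples are defined on $\RR^3$, the lowest possible dimension. They are
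explicit $42$-valued harmonic spinors, obtained from an integral
representation and from Klein's reflection group.
\end{abstract}

\section{Introduction}\label{sec:intro}
Let $\cA_Q(\RR^n)$ be the space of unordered $Q$-tuples of points of
$\RR^n$, and let $u=\sum_{i=1}^Q\pt{u_i}$ be a $W^{1,2}_{\rm loc}$ map from a
domain of $\RR^m$ to $\cA_Q(\RR^n)$, in the sense of \cite{Al,DS1}. We call
$u$ {\em Dirichlet minimizing\/} if, on each relatively compact ball, it has
the least energy $\int|Du|^2=\int\sum_i|Du_i|^2$ among $Q$-valued maps with
the same trace. If $u$ is not identically $Q\pt{0}$ and $u(p)=Q\pt{0}$, the
{\em frequency\/} of $u$ at $p$ is the positive number
\begin{equation}
I_u(p)=\lim_{r\to0}\;
\frac{r\int_{B_r(p)}|Du|^2}{\int_{\partial B_r(p)}|u|^2}\;.
\label{eq:freq}
\end{equation}
It plays the part of an order of vanishing. Every blow-up of $u$ at $p$ is a
non-zero minimizer on $\RR^m$ which is homogeneous of degree $I_u(p)$, and a
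non-zero homogeneous minimizer of degree $\mu>0$ has frequency $\mu$ at the
origin \cite[Chapter 3]{DS1}. These functions are the linear models for
branch points of area minimizing currents, and the singularity degree of
such a point is defined by means of their frequencies \cite{DSk}.

For $Q=1$ the frequency is an integer. For $m=2$ and any $Q$ it is rational
\cite[Proposition 5.1]{DS1}. In higher dimensions the classical examples come
from complex varieties \cite{Al,Sp} and again have rational orders of
vanishing. Krummel and Wickramasekera \cite{KW} proved that the blow-up at
$\mathcal H^{m-2}$-almost every branch point depends on two variables only, so
that its degree is rational there too. This leaves the question of whether
the frequency is rational at {\em every\/} point, that is, whether all
homogeneous minimizers have rational degree.

The earlier work closest to ours is that of Taubes and Wu \cite{TW}. They
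found homogeneous two-valued harmonic $1$-forms and spinors on $\RR^3$ which
branch along the rays through the vertices of a regular polyhedron. Their
degrees are defined by eigenvalue problems on the sphere, and we know of no
proof that one of these degrees, or any other frequency, is irrational.
Explicit multiple-valued harmonic functions on $\RR^3$, with a different
kind of branch set, have been obtained by twistor methods by Donaldson
\cite{Do}.

We answer the question in the negative. For each positive number of the form
\begin{equation}
\mu=\frac12\pm\frac{3}{2\pi}\arccos\frac34+3k\qquad(k=0,1,2,\ldots)
\label{eq:mu}
\end{equation}
we construct a function $u:\RR^3\to\cA_{42}(\RR^4)$ with the following
properties:

(i) $u$ is Dirichlet minimizing, non-zero and homogeneous of degree $\mu$;

(ii) its frequency $I_u(0)=\mu$ is transcendental;

(iii) it branches only along three coplanar lines through the origin.

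In Section \ref{sec:min} we reduce the problem to finding finitely many
harmonic spinors on a half-space whose boundary values are permuted by a
reflection. In Section \ref{sec:rep} we use Whittaker's representation of
harmonic functions by null linear forms to write down, for every
non-integral $\mu>0$, spinors with one component vanishing on a half-plane.
In Section \ref{sec:klein} we show that, for the values (\ref{eq:mu}), their
repeated reflections close up after $42$ sheets.

\section{Harmonic spinors and minimization}\label{sec:min}
On $\RR^3$ write $z=x_1+\ii x_2=\rho e^{\ii\phi}$. Let
$\sigma_1,\sigma_2,\sigma_3$ be the Pauli matrices, with
$\sigma_3=\mbox{diag}(1,-1)$, and put $\cD=\sum_j\sigma_j\partial_j$. A map
$\psi=(\psi_1,\psi_2)$ with values in $\CC^2=\RR^4$ is a {\em harmonic
spinor\/} if $\cD\psi=0$, that is,
\begin{equation}
\partial_3\psi_1+2\partial_z\psi_2=0\;,\qquad
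2\partial_{\bar z}\psi_1-\partial_3\psi_2=0\;.
\label{eq:dirac}
\end{equation}
For any map $\psi$ we have
\begin{equation}
|\cD\psi|^2=|D\psi|^2+N(D\psi)\;,\qquad
N(D\psi)=2\sum_{j<k}\mbox{Re}\,
\langle\sigma_j\partial_j\psi,\sigma_k\partial_k\psi\rangle\;.
\label{eq:weitz}
\end{equation}
Since $\sigma_j\sigma_k$ is skew-Hermitian for $j\neq k$, the term $N$ is a
linear combination of the $2\times2$ minors of the real matrix $D\psi$. This
gives the usual calibration argument, for which we claim no novelty
(cf.\ \cite{Sp} for holomorphic sheets). We include it to cover
multiple-valued competitors.

\begin{lemma}\label{lem:null}
Let $N$ be a linear combination, with constant coefficients, of the
$2\times2$ minors of an $n\times m$ matrix. If
$f\in W^{1,2}(\RR^m,\cA_Q(\RR^n))$ equals $Q\pt{0}$ outside a bounded set, then
$\int\sum_iN(Df_i)=0$.
\end{lemma}

\begin{proof}
Suppose first that $f$ is Lipschitz. Its graph is then an integral current
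without boundary \cite[Theorem 2.1]{DS2}. Subtracting $Q$ times the plane
$\RR^m\times\{0\}$ leaves a cycle of compact support. The integral in question
is the value of this cycle on an $m$-form with constant coefficients, and so
is zero.

In general we use the Lipschitz approximation theorem
\cite[Proposition 2.5]{DS1}. On a large ball it gives maps $f^t$ with
Lipschitz constant at most $Ct$ which agree with $f$ outside a set $E_t$ of
measure $o(t^{-2})$ as $t\to\infty$. For large $t$ the map $f^t$ takes the
value $Q\pt{0}$ somewhere, so $|f^t|\leq Ct$. Multiply its values by a fixed
cut-off function equal to $1$ on the support of $f$. This makes $f^t$
compactly supported and preserves the two properties just stated. The
approximate differentials of $f$ and $f^t$ agree almost everywhere outside
$E_t$. Hence the two integrals differ by at most
$C\int_{E_t}|Df|^2+Ct^2|E_t|$, which tends to zero.
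\end{proof}

\begin{proposition}\label{pr:min}
Let $u\in W^{1,2}_{\rm loc}(\RR^3,\cA_Q(\CC^2))$ satisfy $\cD u_i=0$ almost
everywhere, for all $i$. Then $u$ is Dirichlet minimizing.
\end{proposition}

\begin{proof}
Let $v$ have the same trace as $u$ on the boundary of a ball $B$. Extend both
$u|_B$ and $v$ outside $B$ by $\sum_i\pt{\chi u_i}$, where $\chi$ is a cut-off
function equal to $1$ on $B$. Lemma \ref{lem:null}, applied to the two
extensions, gives $\int_B\sum_iN(Dv_i)=\int_B\sum_iN(Du_i)$. By
(\ref{eq:weitz}),
\[
\int_B|Dv|^2-\int_B|Du|^2=\int_B\sum_i|\cD v_i|^2\geq0\;.\qedhere
\]
\end{proof}

\begin{example}
The spinor $(f(z),0)$ is harmonic when $f$ is holomorphic. Taking for $f$ the
$Q$ branches of $z^{p/Q}$, with $p$ a positive integer, we recover the
familiar minimizers of degree $p/Q$.
\end{example}

Our examples will be assembled from single-valued spinors on the half-space
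$H=\{x_3>0\}$. We write $x^*=(x_1,x_2,-x_3)$.

\begin{definition}
For $\mu>0$, let $\mathcal S_\mu$ be the vector space of harmonic spinors on
$H$ which are homogeneous of degree $\mu$ and belong to $W^{1,2}(H\cap B_1)$.
\end{definition}

\begin{proposition}\label{pr:reflect}
Let $\psi^1,\ldots,\psi^Q\in\mathcal S_\mu$, and suppose that their traces
satisfy
\begin{equation}
\sum_i\pt{\sigma_3\psi^i}=\sum_i\pt{\psi^i}
\quad\mbox{almost everywhere on }\partial H\;.
\label{eq:match}
\end{equation}
Then the function
\[
u(x)=\left\{\begin{array}{ll}
\sum_i\pt{\psi^i(x)} & (x_3>0)\\[1ex]
\sum_i\pt{\sigma_3\psi^i(x^*)} & (x_3<0)
\end{array}\right.
\]
is Dirichlet minimizing on $\RR^3$ and homogeneous of degree $\mu$.
\end{proposition}

\begin{proof}
By (\ref{eq:dirac}), $\sigma_3\psi(x^*)$ is a harmonic spinor whenever $\psi$
is. On the two sides of $\partial H$ the function $u$ is locally of class
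$W^{1,2}$ up to the boundary, and its two traces agree by (\ref{eq:match}).
Hence $u\in W^{1,2}_{\rm loc}(\RR^3,\cA_Q(\CC^2))$, and Proposition
\ref{pr:min} applies.
\end{proof}

\section{Representation of homogeneous spinors}\label{sec:rep}
In this section $\mu$ is any positive number which is not an integer. The
linear forms
\[
\ell_s(x)=x_3+\ii(x_1\cos s+x_2\sin s)\qquad(s\in\RR)
\]
have null gradient, and their powers are the harmonic functions which appear
in Whittaker's integral formula \cite[Chapter XVIII]{WW}. We have
$2\partial_z\ell_s=\ii e^{-\ii s}$ and $2\partial_{\bar z}\ell_s=\ii e^{\ii s}$.
So $\ell_s^\mu\,(1,\ii e^{\ii s})$, with the principal value of the power,
satisfies (\ref{eq:dirac}) on $H$. For $j\in\ZZ$ put
\[
\Psi_j=\frac1{2\pi}\int_0^{2\pi}\ell_s^\mu\,(1,\ii e^{\ii s})\,e^{\ii js}\,ds\;.
\]
On the unit hemisphere each component of $\Psi_j$ is an exponential in $\phi$
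times a solution of the associated Legendre equation. It is therefore smooth
up to the equator, and $\Psi_j\in\mathcal S_\mu$.

To describe the boundary values, set
\[
\gamma(x)=\frac{\Gamma(x/6)}{\Gamma\big((x+3)/6\big)}
\]
and
\begin{equation}
\begin{array}{l}
A_j=\gamma(j-\mu)\,\gamma(j-\mu+2)\,\gamma(j+\mu+3)\;,\\[0.5ex]
B_j=\gamma(j-\mu+1)\,\gamma(j+\mu+2)\,\gamma(j+\mu+4)\;.
\end{array}
\label{eq:AB}
\end{equation}
These numbers are finite and non-zero. They satisfy
\begin{equation}
A_j,\;B_j=O\big(|j|^{-3/2}\big)\qquad(j\to\pm\infty)\;.
\label{eq:decay}
\end{equation}
For $j\to+\infty$ this follows from Stirling's formula. For $j\to-\infty$ we
use also
$\gamma(x)=\cot(\pi x/6)\,\Gamma(\frac12-\frac x6)/\Gamma(1-\frac x6)$, in
which the cotangent takes only finitely many values at the arguments
concerned.

We shall twice need Cauchy's beta integral
\begin{equation}
\int_{-\pi/2}^{\pi/2}(\cos t)^\alpha e^{\ii\beta t}\,dt=
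\frac{2^{-\alpha}\,\pi\,\Gamma(\alpha+1)}
{\Gamma\big(1+\frac{\alpha+\beta}2\big)\,\Gamma\big(1+\frac{\alpha-\beta}2\big)}
\qquad(\alpha>-1)\;.
\label{eq:beta}
\end{equation}

\begin{lemma}\label{lem:modes}
A constant multiple $\widehat\Psi_j$ of $\Psi_j$ has the boundary values
\[
\rho^\mu\big(A_je^{\ii j\phi},\;B_je^{\ii(j+1)\phi}\big)\;.
\]
\end{lemma}

\begin{proof}
On $\partial H$ we have $\ell_s=\ii\rho\cos(s-\phi)$, so that
$\Psi_j=\rho^\mu\big(c_je^{\ii j\phi},\,\ii c_{j+1}e^{\ii(j+1)\phi}\big)$,
where
\[
c_j=\frac1{2\pi}\int_0^{2\pi}(\ii\cos s)^\mu e^{\ii js}\,ds
=\frac{\ii^j\cos\big(\frac\pi2(\mu-j)\big)\,\Gamma(\mu+1)}
{2^\mu\,\Gamma\big(1+\frac{\mu+j}2\big)\,\Gamma\big(1+\frac{\mu-j}2\big)}
\neq0\;.
\]
Here we have split the integral according to the sign of $\cos s$ and used
(\ref{eq:beta}). By the reflection formula for $\Gamma$,
\[
\frac{\ii c_{j+1}}{c_j}=
\frac{\Gamma\big(\frac{j+\mu+2}2\big)}{\Gamma\big(\frac{j+\mu+3}2\big)}\cdot
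\frac{\Gamma\big(\frac{j-\mu+1}2\big)}{\Gamma\big(\frac{j-\mu}2\big)}\;.
\]
Gauss's triplication formula gives
\[
\frac{\Gamma(x/2)}{\Gamma\big((x+1)/2\big)}
=\frac1{\sqrt3}\,\frac{\gamma(x)\,\gamma(x+2)}{\gamma(x+1)}\;.
\]
Applying this with $x=j+\mu+2$ and with $x=j-\mu$, we find that
$\ii c_{j+1}/c_j=B_j/A_j$. Thus we may take
$\widehat\Psi_j=(A_j/c_j)\Psi_j$.
\end{proof}

Now let
\[
w_j=e^{\ii\pi(2j+1)/6}\qquad(j\in\ZZ)\;.
\]
These numbers run periodically through the six roots of $w^6+1$.

\begin{proposition}\label{pr:rep}
For each polynomial $X(w)$, the series
\[
\psi[X]=\sum_{j\in\ZZ}X(w_j)\,\widehat\Psi_j
\]
converges in $W^{1,2}(H\cap B_1)$ to an element of $\mathcal S_\mu$. Its trace
is the continuous function
\begin{equation}
\rho^\mu\Big(\sum_jX(w_j)A_je^{\ii j\phi}\;,\;\;
e^{\ii\phi}\sum_jX(w_j)B_je^{\ii j\phi}\Big)\;.
\label{eq:trace}
\end{equation}
The map $X\mapsto\psi[X]$ is linear, and its kernel consists of the multiples
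of $w^6+1$.
\end{proposition}

\begin{proof}
By (\ref{eq:decay}), the two series in (\ref{eq:trace}) converge uniformly
and in $H^{1/2}(S^1)$. On the hemisphere $S^2_+$, the components of each
partial sum of $\psi[X]$ solve $\Delta f+\mu(\mu+1)f=0$. The Dirichlet
eigenvalues of $S^2_+$ are the numbers $l(l+1)$, $l=1,2,\ldots$, and
$\mu(\mu+1)$ is not among them. Hence every such solution satisfies
$\|f\|_{H^1(S^2_+)}\leq C\|f\|_{H^{1/2}(S^1)}$.

The series therefore converges in $H^1(S^2_+)$ and, by homogeneity, in
$W^{1,2}(H\cap B_1)$. Its sum satisfies (\ref{eq:dirac}) and has the trace
(\ref{eq:trace}). Since no $A_j$ vanishes, the sum is zero exactly when
$X(w_j)=0$ for all $j$.
\end{proof}

The use of this representation is that divisibility of $X$ by certain cubics
forces a component of $\psi[X]$ to vanish on a half-plane. Put
\[
q=e^{\ii\pi(2\mu-1)/6}\;,\qquad\delta=q-q^{-1}\;,\qquad\omega=e^{\ii\pi/3}\;,
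\]
and define
\begin{equation}
\begin{array}{l}
a(w)=(w-\omega q)(w-\omega^{-1}q)(w+q^{-1})
=w^3-\delta w^2+q(\delta w+1)\;,\\[0.5ex]
b(w)=(w-q)(w-\omega^{-2}q^{-1})(w-\omega^{2}q^{-1})
=w^3-\delta w^2-q^{-1}(\delta w+1)\;.
\end{array}
\label{eq:ab}
\end{equation}
Divide $\partial H$ into the six sectors
\[
S_k=\big\{-k\pi/3\leq\phi\leq(1-k)\pi/3\big\}\qquad(k=0,\ldots,5)\;.
\]

\begin{proposition}\label{pr:vanish}
Let $l$ be one of $k$, $k+1$, $k+2$. Then the first component of $\psi[w^la]$
and the second component of $\psi[w^lb]$ vanish on $S_k$.
\end{proposition}

\begin{proof}
Use the reflection formula, then (\ref{eq:beta}) with $\alpha=-\frac12$,
$\beta=\frac x3-\frac12$ and $t=3s-\frac\pi2$. This gives
\begin{equation}
(e^{\ii\pi x/3}-1)\,\gamma(x)
=\frac{2\pi\ii\,e^{\ii\pi x/6}}{\Gamma(1-\frac x6)\,\Gamma(\frac12+\frac x6)}
=C\int_0^{\pi/3}\frac{e^{\ii(x-3/2)s}}{\sqrt{\sin3s}}\,ds\;,
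\label{eq:one}
\end{equation}
with $C$ independent of $x$.

The quotients of $w_j$ by the three roots of $a$ are $e^{\ii\pi x/3}$ with
$x=j-\mu$, $j-\mu+2$, $j+\mu+3$. These are the three arguments of $\gamma$ in
$A_j$. Up to a factor independent of $j$, the number $a(w_j)A_j$ is thus a
product of three integrals of the form (\ref{eq:one}). Each is the Fourier
transform, evaluated at $j$, of a fixed integrable function supported in
$[0,\pi/3]$. Taking their convolution, we obtain
\[
w_j^l\,a(w_j)A_j=\int_{l\pi/3}^{l\pi/3+\pi}h(s)\,e^{\ii js}\,ds
\qquad(j\in\ZZ)
\]
for some integrable function $h$.

By the uniqueness of Fourier coefficients, the first series in
(\ref{eq:trace}) for $X=w^la$ is supported where
$-\phi\in[l\pi/3,\,l\pi/3+\pi]$ modulo $2\pi$. Being continuous, it vanishes
for $-l\pi/3\leq\phi\leq\pi-l\pi/3$. This half-plane contains $S_k$ when
$k\leq l\leq k+2$.

The quotients of $w_j$ by the roots of $b$ are $e^{\ii\pi x/3}$ with
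$x=j-\mu+1$, $j+\mu+2$, $j+\mu+4$. These are the arguments of $\gamma$ in
$B_j$, so the same reasoning applies to the second series for $X=w^lb$.
\end{proof}

We shall use the two cubics alternately. For $k\geq-1$ set
\[
p_k=\left\{\begin{array}{ll}
w^{k+1}a & (k\mbox{ even})\\
q\,w^{k+1}b & (k\mbox{ odd})
\end{array}\right.
\qquad\mbox{and}\qquad\lambda=2(1-q^{-2})\;.
\]
The last proposition shows that, on $S_k$,
\begin{equation}
\sigma_3\psi[p_k]=-(-1)^k\psi[p_k]\;,\qquad
\sigma_3\psi[p_{k\pm1}]=(-1)^k\psi[p_{k\pm1}]\;.
\label{eq:signs}
\end{equation}
All these spinors lie in the span of the first three:

\begin{lemma}\label{lem:rec}
For even $k\geq0$ we have, modulo $w^6+1$,
\begin{equation}
p_{k+2}=\frac\lambda2\,(p_k-p_{k+1})+p_{k-1}\;,\qquad
p_{k+3}=\frac{\bar\lambda}2\,(p_{k+1}+p_{k+2})-p_k\;.
\label{eq:rec}
\end{equation}
\end{lemma}

\begin{proof}
From (\ref{eq:ab}),
\begin{align*}
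(w^3-\delta q^{-1}w)\,a
&=w^6-\delta w^5+\delta^2w^4+(q+\delta^2q^{-1})w^3-\delta^2w^2-\delta w\;,\\
(\delta w^2-q)\,b
&=\delta w^5-\delta^2w^4-(q+\delta^2q^{-1})w^3+\delta^2w^2+\delta w+1\;.
\end{align*}
The substitution $q\mapsto-q^{-1}$ fixes $\delta$ and interchanges $a$ and
$b$. Hence
\begin{align*}
(w^3-\delta q^{-1}w)\,a+(\delta w^2-q)\,b&=w^6+1\;,\\
(w^3+\delta q\,w)\,b+(\delta w^2+q^{-1})\,a&=w^6+1\;.
\end{align*}
Multiply these identities by $w^k$ and by $qw^{k+1}$, respectively. Since
$|q|=1$, we have $\delta q^{-1}=\lambda/2$ and $\delta q=-\bar\lambda/2$, and
(\ref{eq:rec}) follows.
\end{proof}

\section{Closing up with Klein's lattice}\label{sec:klein}
From now on let $\mu$ be one of the numbers (\ref{eq:mu}). These are the
positive solutions of $\cos\big(\pi(2\mu-1)/3\big)=3/4$, and none is an
integer. Then
\[
q^2=\frac{3\pm\ii\sqrt7}4\;,\qquad\lambda=\frac{1\pm\ii\sqrt7}2\;,
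\]
so that
\begin{equation}
\lambda+\bar\lambda=1\;,\qquad\lambda\bar\lambda=2\;.
\label{eq:lambda}
\end{equation}
In $\CC^3$, with its standard Hermitian product, consider the lattice
\[
L=\big\{v\in\ZZ[\lambda]^3:\;v_1\equiv v_2\equiv v_3\!\!\pmod\lambda\,,\quad
v_1+v_2+v_3\equiv0\!\!\pmod{\bar\lambda}\big\}\;.
\]
Let $R$ be the set of its vectors with $|v|^2=4$. For $r\in R$ let
\[
T_rv=v-\tfrac12\langle v,r\rangle\,r
\]
be the unitary reflection in $r$. The lattice $L$ is classical, and the $T_r$
generate Klein's reflection group of order $336$ (see \cite{El}). We need
only the following facts.

\begin{lemma}\label{lem:klein}
The set $R$ consists of the $42$ vectors obtained from
\[
(2,0,0)\;,\qquad(0,\lambda,\lambda)\;,\qquad(1,1,\bar\lambda)
\]
by permutations and changes of sign of the coordinates. It is preserved by
$\pm T_r$ for each $r\in R$.
\end{lemma}

\begin{proof}
The non-zero elements of $\ZZ[\lambda]$ of norm at most $4$ are $\pm1$, of
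norm $1$; $\pm\lambda,\pm\bar\lambda$, of norm $2$; and
$\pm2,\pm\lambda^2,\pm\bar\lambda^2$, of norm $4$. So the coordinates of a
vector of $R$ have norms $(4,0,0)$, $(0,2,2)$ or $(1,1,2)$, in some order. The
congruences defining $L$ select exactly the $6+12+24$ vectors listed.

If $v,r\in L$, then $\langle v,r\rangle\equiv v_1\sum_i\bar r_i\equiv0$ modulo
$\lambda$. Interchanging $v$ and $r$ and conjugating gives
$\langle v,r\rangle\equiv0$ modulo $\bar\lambda$. By (\ref{eq:lambda}),
$\langle v,r\rangle$ is divisible by $2$. Thus, for $r\in R$, the isometry
$T_r$ preserves $L$, and hence $R$.
\end{proof}

\begin{proposition}\label{pr:close}
There is a non-zero complex linear map $v\mapsto\psi_v$ from $\CC^3$ to
$\mathcal S_\mu$, and there are vectors $r_0,\ldots,r_5\in R$, such that
\begin{equation}
\sigma_3\psi_v=\psi_{(-1)^kT_{r_k}v}\quad\mbox{on }S_k
\qquad(v\in\CC^3,\;k=0,\ldots,5)\;.
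\label{eq:equiv}
\end{equation}
\end{proposition}

\begin{proof}
Define vectors of $R$ by
\[
\begin{array}{lll}
r_{-1}=(0,\lambda,\lambda)\;,&r_0=(2,0,0)\;,&r_1=(0,2,0)\;,\\[0.5ex]
r_2=(\lambda,0,\lambda)\;,&r_3=(-1,\bar\lambda,1)\;,&
r_4=(-\bar\lambda,1,-1)\;,
\end{array}
\]
and $r_5=-r_{-1}$, $r_6=-r_0$. They satisfy the recurrence (\ref{eq:rec}).
Indeed, (\ref{eq:lambda}) gives $\lambda(\lambda+1)=-2\bar\lambda$ and
$\lambda(\lambda-1)=-2$, whence
\begin{align*}
\tfrac\lambda2(r_0-r_1)+r_{-1}
&=(\lambda,-\lambda,0)+(0,\lambda,\lambda)=r_2\;,\\
\tfrac{\bar\lambda}2(r_1+r_2)-r_0
&=(1,\bar\lambda,1)-(2,0,0)=r_3\;,\\
\tfrac\lambda2(r_2-r_3)+r_1
&=(-\bar\lambda,-1,-1)+(0,2,0)=r_4\;,\\
\tfrac{\bar\lambda}2(r_3+r_4)-r_2
&=(\lambda,-\lambda,0)-(\lambda,0,\lambda)=r_5\;,\\
\tfrac\lambda2(r_4-r_5)+r_3
&=(-1,-\bar\lambda,-1)+(-1,\bar\lambda,1)=r_6\;.
\end{align*}

The vectors $r_{-1},r_0,r_1$ form a basis of $\CC^3$. Define the linear map by
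$\psi_{r_k}=\psi[p_k]$ for $k=-1,0,1$. It is non-zero by Proposition
\ref{pr:rep}. By the same proposition and Lemma \ref{lem:rec}, the equality
$\psi_{r_k}=\psi[p_k]$ then holds for all $k=-1,\ldots,6$.

Consecutive vectors $r_k$ are orthogonal. For $r_3$ and $r_4$ this is the
relation $\lambda+\bar\lambda-1=0$, and for the other pairs it is immediate.
Also $r_{k-1}$ and $r_{k+1}$ are linearly independent. So, for
$k=0,\ldots,5$, the vectors $r_{k-1},r_k,r_{k+1}$ form a basis in which
$T_{r_k}=\mbox{diag}(1,-1,1)$. On this basis, (\ref{eq:equiv}) is exactly
(\ref{eq:signs}).
\end{proof}

We can now state our main result.

\begin{theorem}\label{th:main}
Let
\[
\mu=\frac12\pm\frac{3}{2\pi}\arccos\frac34+3k\;,\qquad k\in\{0,1,2,\ldots\}\;.
\]
Then the formula
\[
u(x)=\left\{\begin{array}{ll}
\sum_{v\in R}\pt{\psi_v(x)} & (x_3\geq0)\\[1ex]
\sum_{v\in R}\pt{\sigma_3\psi_v(x^*)} & (x_3\leq0)
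\end{array}\right.
\]
defines a function $u:\RR^3\to\cA_{42}(\RR^4)$ with the following properties.

(a) It is Dirichlet minimizing, non-zero and homogeneous of degree $\mu$.

(b) Its frequency at the origin is $\mu$, which is a transcendental number.

(c) Away from the three lines $\{x_3=0,\ \mbox{\rm Im}\,z^3=0\}$, it is
locally a sum of $42$ single-valued harmonic functions.
\end{theorem}

\begin{proof}
(a) By Lemma \ref{lem:klein}, each map $(-1)^kT_{r_k}$ permutes $R$. Hence
(\ref{eq:equiv}) gives the matching condition (\ref{eq:match}) on each of the
six sectors, and Proposition \ref{pr:reflect} applies. As $R$ spans $\CC^3$,
some $\psi_v$ with $v\in R$ is non-zero.

(b) By (a), the frequency is $\mu$. Put $\tau=(2\mu-1)/3$, so that
$e^{\ii\pi\tau}=q^2$. The number $q^2+q^{-2}=3/2$ is not an algebraic integer.
So $q^2$ is not a root of unity, and $\tau$ is irrational. By the
Gelfond--Schneider theorem, $e^{\ii\pi\tau}$ is transcendental whenever $\tau$
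is algebraic and irrational. Since $q^2$ is algebraic, $\tau$ and $\mu$ are
transcendental.

(c) This is clear off $\partial H$. Near an interior point of $S_k$, extend
$\psi_v$ to $x_3<0$ by $\sigma_3\psi_{v'}(x^*)$, where $v'=(-1)^kT_{r_k}v$. The
two traces agree by (\ref{eq:equiv}). The extension is therefore a weak
solution of (\ref{eq:dirac}), and so is smooth and harmonic.
\end{proof}

\begin{example}
The first four frequencies given by the theorem are approximately $0.155$,
$0.845$, $3.155$ and $3.845$. Thus transcendental frequencies of arbitrarily
large size occur with $m$, $n$ and $Q$ all fixed.
\end{example}

\begin{corollary}
Dirichlet minimizing multiple-valued functions on $\RR^m$ with an irrational
frequency exist if and only if $m\geq3$. For all $m\geq3$, $n\geq4$ and
$Q\geq42$, each number (\ref{eq:mu}) is the degree of a non-zero homogeneous
minimizer $\RR^m\to\cA_Q(\RR^n)$. The graph of such a minimizer is not
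subanalytic at the origin.
\end{corollary}

\begin{proof}
For $m=1$ minimizers are sums of affine functions, and for $m=2$ their
frequencies are rational \cite[Proposition 5.1]{DS1}.

For $m\geq3$, regard $u$ as a function on $\RR^3\times\RR^{m-3}$ with values
in $\RR^4\subset\RR^n$, and add $Q-42$ zero sheets. Let $N$ be the form in
(\ref{eq:weitz}), applied to the upper left $4\times3$ block of an
$n\times m$ matrix $P$. Then $|P|^2+N(P)\geq0$, with equality on the
differentials of all the sheets. So the proof of Proposition \ref{pr:min}
applies.

Finally, choose $x$ with $u(x)\neq Q\pt{0}$. If the graph were subanalytic,
the function $t\mapsto\max_i|u_i(tx)|$ would be subanalytic near $t=0$, and so
would have a Puiseux expansion. But it is a non-zero multiple of $t^\mu$.
\end{proof}

\noindent{\bf Remark} \ We do not claim that $42$ sheets or four target
dimensions are the fewest possible; in particular, the construction does not
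decide the case $Q=2$. Nor does it show that the numbers (\ref{eq:mu}) which
exceed $1$ occur as singularity degrees of area minimizing currents. For
that, one would have to realize $u$ as a blow-up of such a current.

\begin{thebibliography}{99}

\bibitem{Al} F. J. Almgren, Jr., {\em Almgren's Big Regularity Paper}, World
Scientific, 2000.

\bibitem{DSk} C. De Lellis and A. Skorobogatova, {\em The fine structure of
the singular set of area-minimizing integral currents I: the singularity
degree of flat singular points}, arXiv:2304.11552.

\bibitem{DS1} C. De Lellis and E. Spadaro, {\em $Q$-valued functions
revisited}, Mem. Amer. Math. Soc. {\bf 211} (2011), no.~991.

\bibitem{DS2} C. De Lellis and E. Spadaro, {\em Multiple valued functions and
integral currents}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) {\bf 14} (2015),
1239--1269.

\bibitem{Do} S. K. Donaldson, {\em Twistor construction of some multivalued
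harmonic functions on $\RR^3$}, preprint, 2025.

\bibitem{El} N. D. Elkies, {\em The Klein quartic in number theory}, in: The
Eightfold Way, MSRI Publ. {\bf 35}, Cambridge Univ. Press, 1999, 51--101.

\bibitem{KW} B. Krummel and N. Wickramasekera, {\em Fine properties of branch
point singularities: Dirichlet energy minimizing multi-valued functions},
arXiv:1711.06222.

\bibitem{Sp} E. Spadaro, {\em Complex varieties and higher integrability of
Dir-minimizing $Q$-valued functions}, Manuscripta Math. {\bf 132} (2010),
415--429.

\bibitem{TW} C. H. Taubes and Y. Wu, {\em Examples of singularity models for
$\ZZ/2$ harmonic $1$-forms and spinors in dimension $3$}, arXiv:2001.00227.

\bibitem{WW} E. T. Whittaker and G. N. Watson, {\em A Course of Modern
Analysis}, 4th edition, Cambridge Univ. Press, 1927.

\end{thebibliography}

\end{document}
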